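\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\SI}{\mathcal{SI}}
\newcommand{\K}{\mathcal K}
\newcommand{\m}{\mathfrak m}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\SMod}{\operatorname{SMod}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\pr}{\operatorname{pr}}

\title{Rational abelianizations of hyperelliptic Torelli groups}
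\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the rational abelianization of the hyperelliptic Torelli
group in every genus $g\geqslant4$. It is detected by the second
Johnson homomorphisms at the Weierstrass points, the Casson--Morita
homomorphism, and the inclusion into the level four hyperelliptic
mapping class group. Its dimension is $(20g^4+36g^3-5g^2-9g-6)/6$.
It follows that, for odd $n\geqslant9$, the rational abelianization
of the level $\ell$ braid group $B_n[\ell]$ depends only on
$\gcd(\ell,4)$. The bound on the genus is sharp.
\end{abstract}

\noindent\textbf{Keywords:} Hyperelliptic Torelli group; Burau
representation; congruence subgroups of braid groups; abelianization.

\section{Introduction}\label{sec:introduction}

Let $\iota$ be a hyperelliptic involution of the closed oriented
surface $\Sigma_g$, and let $\Omega$ be its set of $2g+2$ fixed
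points. The hyperelliptic mapping class group $\SMod_g$ is the
centralizer of $\iota$ in the mapping class group. It acts on
$H:=H_1(\Sigma_g;\Z)$. The hyperelliptic Torelli group and the
level $\ell$ subgroup are
\[
 \SI_g:=\ker\bigl(\SMod_g\to\Sp(H)\bigr),\qquad
 \SMod_g[\ell]:=\ker\bigl(\SMod_g\to\Sp(H/\ell H)\bigr).
\]
For $n=2g+1$, the braid group $B_n$ maps to $\SMod_g$, and its
action on $H$ is the reduced Burau representation at $t=-1$.
The preimage of $\SMod_g[\ell]$ is the level $\ell$ braid group
$B_n[\ell]$.

For the full Torelli group, Johnson~\cite{Johnson85} computed the
abelianization. Hain~\cite{Hain95} deduced that, in genus at least
$3$, finite-index subgroups of the mapping class group containing
the Torelli group have first Betti number zero. We solve the
corresponding two problems for $\SI_g$, with rational coefficients.

The group $\SI_g$ is the fundamental group of a component of the
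branch locus of the period map; see~\cite{Hain06} for questions
about its topology. Mess~\cite{Mess} showed that $\SI_2$ is free of
infinite rank. Brendle, Margalit and Putman~\cite{BMP} proved that
$\SI_g$ is generated by twists about $\iota$-invariant separating
curves.

Several abelian quotients of $\SI_g$ are known. Morita's
homomorphisms~\cite{Morita89,Morita91} restrict to it, and those
attached to Weierstrass points are related to Collino
cycles~\cite{Colombo,LW}. Kordek and Margalit~\cite{KM} proved that
\begin{equation}\label{eq:KM}
 \dim H_1(B_n[4];\Q)=3\binom n4+3\binom n3+\binom n2,
\end{equation}
and obtained the lower bound $(20g^4+12g^3-5g^2+9g-6)/6$ for
$\dim H_1(\SI_g;\Q)$. We show that these sources together account
for all of $H_1(\SI_g;\Q)$.

Write $V_\lambda$ for the irreducible algebraic representation of
$\Sp_{2g}$ with highest weight $\lambda$, and
$\pr:\Sym^k(\Lambda^2H_\Q)\to V_{k,k}$ for the equivariant
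projection. For a symplectic summand $U\subseteq H$ with symplectic
bivector $\omega_U$, put
\[
 w_k(U):=\pr(\omega_U^k)\in V_{k,k}.
\]
Let $\Q^\Omega_0$ be the space of linear combinations of points of
$\Omega$ whose coefficients sum to zero.

\begin{theorem}\label{thm:main}
For $g\geqslant4$, there is an isomorphism of $\SMod_g$-modules
\begin{equation}\label{eq:main}
 H_1(\SI_g;\Q)\cong V_{2,2}\oplus(V_{1,1}\otimes\Q_0^\Omega)
 \oplus\Q\oplus H_1(\SMod_g[4];\Q).
\end{equation}
The last coordinate is induced by inclusion. Suppose that an
$\iota$-invariant curve bounds a subsurface of genus $h$ with
homology $U$, meeting $\Omega$ in the set $A$. The first three
coordinates of its twist are
\begin{equation}\label{eq:coordinates}
 w_2(U),\qquad
 w_1(U)\otimes\Bigl(|A|\sum_{p\notin A}p
 -|\Omega\setminus A|\sum_{p\in A}p\Bigr),\qquad h(g-h).
\end{equation}
In particular,
$\dim H_1(\SI_g;\Q)=(20g^4+36g^3-5g^2-9g-6)/6$.
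\end{theorem}

The analogue of Hain's theorem says that no new rational first
homology appears beyond level four.

\begin{theorem}\label{thm:finite-index}
Let $g\geqslant4$, and let $G\leqslant\SMod_g$ be a subgroup of
finite index containing $\SI_g$. Then inclusion induces an
isomorphism
\[
 H_1(G;\Q)\xrightarrow{\;\cong\;}H_1(G\cdot\SMod_g[4];\Q).
\]
\end{theorem}

\begin{corollary}\label{cor:braid}
Let $n\geqslant9$ be odd and $\ell\geqslant1$. Then
\[
 \dim H_1(B_n[\ell];\Q)=
 \begin{cases}
 1&\text{if $\ell$ is odd},\\
 \binom n2&\text{if $\ell\equiv2\pmod4$},\\
 3\binom n4+3\binom n3+\binom n2&\text{if $4\mid\ell$}.
 \end{cases}
\]
The kernel of the Burau representation of $B_n$ at $t=-1$ has
rational abelianization $H_1(\SI_{(n-1)/2};\Q)\oplus\Q$.
\end{corollary}

\begin{remark}
Both theorems fail for $g=3$; see Section~\ref{sec:genus-three}.
For the stabilizer in $B_n$ of a surjection from $H$ onto a fixed
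group of odd order, Landesman and Levy~\cite{LL} computed the
rational homology in each degree when $n$ is sufficiently large.
Theorem~\ref{thm:finite-index} concerns only degree one, but its
range does not depend on the subgroup. We do not determine the
torsion in $H_1(\SI_g;\Z)$.
\end{remark}

The proof starts from the supported correction that
Yang~\cite[\S5]{Yang} uses for higher spin Torelli groups. To compute
how a mapping class acts on the class of a separating twist, one
multiplies it by elements supported on the two sides of the curve
until it lies in the subgroup under study. In~\cite{Yang} this can
be done for every Torelli element when both sides have genus at
least $2$, and the lantern relation handles the other curves.
Here it can be done only for elements preserving the homological
splitting defined by the curve. This gives a quadratic relation for
each difference of two nested twists whose genera differ by one.

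In place of the lantern relation we use a disk-pushing subgroup,
which contains many such differences. Its image $Q$ in
$M:=H_1(\SI_g;\C)$ is a finitely generated module over a Laurent
polynomial ring. The quadratic relations force $Q$ to be supported
on characters of order at most $2$. Bounded generation of
$\Sp_{2g}(\Z)$ then shows that $M$ is finite-dimensional, and
superrigidity decomposes it as $\bigoplus V_\lambda\otimes M_\lambda$.
The same relations, expanded at the trivial character, determine
$M_\lambda$ for $\lambda\ne0$. Controlling a module through its
support follows Dimca and Papadima~\cite{DP}. The use of bounded
generation follows Gaifullin~\cite{Gaifullin}.

Section~\ref{sec:preliminaries} collects the results we quote and
constructs the coordinates~\eqref{eq:coordinates}.
Section~\ref{sec:correction} derives the quadratic relations, and
Sections~\ref{sec:support} and~\ref{sec:trivial} analyze them at the
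nontrivial and trivial characters. Section~\ref{sec:finite}
decomposes $M$, and Section~\ref{sec:multiplicities} proves
Theorem~\ref{thm:main}. Finite-index subgroups are treated in
Section~\ref{sec:subgroups} and genus three in
Section~\ref{sec:genus-three}.

\section{Preliminaries}\label{sec:preliminaries}

We assume $g\geqslant4$ until Section~\ref{sec:genus-three}.
From Section~\ref{sec:correction} on, $V_\lambda$ denotes the
complex representation.

\subsection{The symplectic group}

Let $\omega$ be the intersection form and $\Sp[\ell]$ the level
$\ell$ subgroup of $\Sp(H)$. For $v\in H$, and for $u,z\in H$ with
$\omega(u,z)=0$, put
\[
 T_v(y):=y+\omega(v,y)v,\qquad
 E_{u,z}(y):=y+\omega(u,y)z+\omega(z,y)u.
\]
Then $E_{u,z}=E_{z,u}$, and
\begin{equation}\label{eq:eichler}
 T_{u+z}^k=T_u^k\,T_z^k\,E_{u,kz},\qquad
 E_{u,z}E_{u,z'}=E_{u,z+z'}T_u^{\omega(z,z')}.
\end{equation}
The three factors in the first formula commute.
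We use the following facts, all valid for $g\geqslant3$.
\begin{enumerate}[(S1)]
\item The group $\Sp[\ell]$ is generated by the elements
$T_v^\ell$~\cite{Mennicke}.
\item The group $\Sp(H)$ is a product of finitely many cyclic
subgroups, each generated by some $T_v$ or $E_{u,z}$~\cite{Tavgen}.
\item A finite-dimensional complex representation of a finite-index
subgroup of $\Sp(H)$ has the form
$\bigoplus_\lambda V_\lambda\otimes M_\lambda$, where the action on
each $M_\lambda$ factors through a finite group~\cite[\S16]{BMS}.
In particular, it is semisimple.
\item A finite-index subgroup of $\Sp(H)$ is Zariski dense and has
Betti numbers $b_1=0$ and $b_2=1$; see~\cite{Borel} and
\cite[\S3]{Hain97}.
\item If $U\subseteq H$ is a symplectic summand of rank $2$, then
$V_\lambda$ has a nonzero $\Sp(U)\times\Sp(U^\perp)$-invariant vector
only when $\lambda=(k,k)$ with $k\geqslant0$. In that case the
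invariants form a line~\cite[\S12.3]{GW}.
\end{enumerate}
Let $U=\langle x,y\rangle$ with $\omega(x,y)=1$, and let
$0\ne z\in U^\perp$. The element $X_z:=E_{x,z}-1$ of the symplectic
Lie algebra sends $x\wedge y$ to $x\wedge z$ and kills $x\wedge z$.
Since $(x\wedge z)^k$ is a highest weight vector for a suitable
Borel subgroup,
\begin{equation}\label{eq:nonzero}
 X_z^k\,w_k(U)=k!\,\pr\bigl((x\wedge z)^k\bigr)\ne0.
\end{equation}
Thus $w_k(U)$ spans the line in (S5).

\subsection{Symmetric separating curves}

Let $S:=\Sigma_g/\iota$, a sphere with marked set $\Omega$.
By~\cite{BH}, $\SMod_g/\langle\iota\rangle\cong\Mod(S,\Omega)$.
As $\iota$ acts on $H$ by $-1$, we may regard $\SI_g$ as a normal
subgroup of $\Mod(S,\Omega)$.

Let $\Gamma$ be the image of $\SMod_g$ in $\Sp(H)$.
By A'Campo~\cite{ACampo}, the pure braid group on $2h+1$ strands
maps onto the level two subgroup of $\Sp_{2h}(\Z)$. Moreover,
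$\Gamma$ contains $\Sp[2]$, and $\SMod_g[2]$ is the subgroup fixing
$\Omega$ pointwise. Put
\[
 M:=H_1(\SI_g;\C).
\]
This is a $\Gamma$-module on which $-1$ acts trivially.

Call a simple closed curve $\delta\subset S\setminus\Omega$
\emph{odd} if each side contains an odd number of marked points.
A side with $2h+1$ points lifts to a subsurface of genus $h$, whose
homology we call the homology of that side. The twist about the
preimage of $\delta$ lies in $\SI_g$ and corresponds to
$T_\delta^2$. Let $[\delta]\in M$ be its class; it is zero if one
side has a single marked point. These twists generate
$\SI_g$~\cite[Theorem~A]{BMP}, so the classes $[\delta]$ span $M$.
Let $M^{(1)}$ be the submodule spanned by the classes of curves
surrounding three points.

\subsection{The Johnson and Casson--Morita homomorphisms}

Let $\K_{g,1}$ be the group generated by separating twists on a
genus $g$ surface with one boundary component.
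Morita~\cite{Morita89,Morita91} showed that there are homomorphisms
\[
 \tau_2:\K_{g,1}\to\Sym^2(\Lambda^2H_\Q)/\Lambda^4H_\Q,\qquad
 d_{\mathrm M}:\K_{g,1}\to\Q
\]
which, after rescaling, take the values $\omega_U^2$ and $h(h-1)$ on
the twist about a curve bounding a genus $h$ subsurface with
homology $U$.

\begin{proposition}\label{prop:existence}
The formulas~\eqref{eq:coordinates} define $\SMod_g$-equivariant
homomorphisms on $\SI_g$.
\end{proposition}
\begin{proof}
The rule
\begin{align*}
 (a\wedge b)(c\wedge d)\longmapsto{}&
 2\omega(a,b)\,c\wedge d+2\omega(c,d)\,a\wedge b
 +\omega(a,c)\,b\wedge d\\
 &-\omega(a,d)\,b\wedge c-\omega(b,c)\,a\wedge d
 +\omega(b,d)\,a\wedge c
\end{align*}
vanishes on $\Lambda^4H_\Q$ and sends $\omega_U^2$ to
$(4h+2)\omega_U$. Hence $\tau_2$ gives homomorphisms with values
$w_2(U)$, $(2h+1)w_1(U)$ and $h(2h+1)$. Combining the last one with
$d_{\mathrm M}$ gives the value
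\[
 (g-1)h(2h+1)-(2g+1)h(h-1)=3h(g-h).
\]
The values $w_2(U)$, $(2h+1)w_1(U)$ and $h(g-h)$ vanish on the
boundary twist.

Each $p\in\Omega$ is fixed by $\SI_g$, so it determines a map from
$\SI_g$ to $\K_{g,1}$ modulo the boundary twist. Under this map, $U$
is the homology of the side not containing $p$. We obtain the first
and third coordinates. Since $w_1(U^\perp)=-w_1(U)$, we also obtain
the coefficient of $p$ in the second. Equivariance can be checked
on twists, where it is clear.
\end{proof}

\section{Supported corrections and disk pushing}\label{sec:correction}

The following is the form that~\cite[(5.1)]{Yang} takes in our
setting.

\begin{lemma}\label{lem:correction}
Let $\delta$ be an odd curve and $U$ the homology of one side.
Every element of $\Sp[2]$ preserving $U$ fixes $[\delta]$.
\end{lemma}
\begin{proof}
Lift the element to $f\in\SMod_g$. Its restrictions to $U$ and
$U^\perp$ have level two. By A'Campo's theorem they are realized by
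pure braids supported on the two sides of $\delta$. Let $u$ be the
product of their lifts. Then $fu^{-1}\in\SI_g$, and $u$ commutes with
the twist $T$ about the preimage of $\delta$. Hence
$fTf^{-1}=(fu^{-1})T(fu^{-1})^{-1}$ has the same class as $T$ in $M$.
\end{proof}

\subsection{Loops and their double covers}

Fix an embedded arc in $S$ meeting $\Omega$ exactly in its endpoints
$q,q'$. Its preimage is a nonseparating curve, with class $x\in H$.
Let $\Delta$ be a disk neighborhood of the arc, and put
$\Omega':=\Omega\setminus\{q,q'\}$ and $m:=|\Omega'|=2g$.
Collapsing $\Delta$ to a point $*$ gives a sphere $S'$. Let $\Sigma'$
be its double cover branched over $\Omega'$, and set
\[
 F:=\pi_1(S'\setminus\Omega',*),\qquad
 H':=H_1(\Sigma';\Z)=x^\perp/\Z x.
\]
Let $P$ be the pure braid group of the disk complementary to
$\Delta$. It acts on $F$, on $M$ and on $H'$. Its image in $\Sp(H')$
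has finite index by A'Campo's theorem.

The subgroup $\widetilde F\leqslant P$ obtained by pushing $\Delta$
is a central extension of $F$ by
$\langle T_{\partial\Delta}\rangle$~\cite[\S4.2]{FM}.
Let $\gamma$ be a simple loop at $*$, with a chosen inside containing
the set $A\subseteq\Omega'$. There are two curves $\gamma^-$ and
$\gamma^+$ in $S$ parallel to $\gamma$, surrounding $A$ and
$A\cup\{q,q'\}$ respectively. We orient all such loops in the same
sense around their insides, chosen so that $\gamma$ is the image of
$T_{\gamma^+}T_{\gamma^-}^{-1}\in\widetilde F$.
If $|A|$ is odd, the inside and outside of $\gamma$ give an
orthogonal splitting
\[
 H'=L_\gamma\oplus R_\gamma.
\]

A \emph{standard tuple} is a geometric generating system
$(\xi_1,\dots,\xi_m)$ of $F$, consisting of loops around single
points, with $\xi_1\cdots\xi_m=1$. Any product of distinct entries
in increasing order is a simple loop around the corresponding points.
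If $\gamma$ is such a product of three entries, the product of two of
them has class in $L_\gamma$. The product of two consecutive entries
not among the three has class in $R_\gamma$. Standard tuples are
preserved by the Hurwitz moves on consecutive entries,
\[
 (\xi,\eta)\mapsto(\eta,\eta^{-1}\xi\eta),\qquad
 (\xi,\eta)\mapsto(\xi\eta\xi^{-1},\xi).
\]
In particular, they are preserved by conjugating a block of
consecutive entries by its product.

Let $F^+\leqslant F$ consist of the words of even length. Lifting
loops gives a surjection $F^+\to H'$; let $K$ be its kernel. Then $K$
is normal in $F$, and each odd element of $F/K$ is an involution
inverting $H'$. The group $K$ is normally generated in $F$ by the
elements
\begin{equation}\label{eq:generators}
 \xi_i^2\quad(1\leqslant i\leqslant m),\qquad
 (\xi_1\xi_i\xi_j)^2\quad(1<i<j\leqslant m).
\end{equation}
Indeed, killing the first family turns $F^+$ into $\pi_1(\Sigma')$.
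The second family then says that its generators $\xi_1\xi_i$ commute.

\subsection{The quadratic relation}

The subgroup $K$ also appears in the Birman exact sequence of Brendle
and Margalit~\cite{BM}. Write $e^z\in\C[H']$ for the group element
corresponding to $z\in H'$.

\begin{proposition}\label{prop:push}
There is a $P$-equivariant homomorphism $\theta:K\to M$ such that
\begin{equation}\label{eq:theta}
 \theta(\gamma^2)=[\gamma^+]-[\gamma^-]
\end{equation}
for every odd simple loop $\gamma$. The span $Q$ of its image is an
$F/K$-module, finitely generated over $\C[H']$. The transvection
$T_x$ acts trivially on $Q$ and, for a suitable sign of $x$, the
element $e^z$ acts as $E_{x,2z}$. Moreover,
\begin{equation}\label{eq:quadratic}
 (e^l-1)(e^r-1)\,\theta(\gamma^2)=0
 \qquad(l\in L_\gamma,\ r\in R_\gamma).
\end{equation}
\end{proposition}
\begin{proof}
For an odd simple loop, $T_{\gamma^+}^2T_{\gamma^-}^{-2}$ is a lift
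of $\gamma^2$ to $\widetilde F\cap\SI_g$.
By~\eqref{eq:generators}, every element of $K$ has a lift to this
group. The lift is unique, because $T_{\partial\Delta}$ acts on $H$
as $\pm T_x^2$. Taking its class defines $\theta$, and uniqueness
gives equivariance.

The half twist in $\Delta$ commutes with $\widetilde F$ and induces
$T_x$. Hence $T_x$ acts trivially on $Q$, and the action of
$\widetilde F$ on $Q$ factors through $F/K$. Finite generation
follows from~\eqref{eq:generators}.

Let $f\in F^+$ have class $z$. The push along $f$ lifts to the
simultaneous push of the two boundary circles of the annulus over
$\Delta$, along loops of classes $z$ and $-z$. With their boundary
orientations, these circles have classes $x$ and $-x$. Modulo powers
of $T_x$, the action on $H$ is therefore
$E_{x,z}E_{-x,-z}=E_{x,2z}$.

Finally, let $U^\pm$ be the homology of the inside of $\gamma^\pm$.
Then $x\in U^+$ and $x\perp U^-$. Lift $l$ to $U^-$ and $r$ to
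$(U^+)^\perp$. The commuting elements $E_{x,2l}$ and $E_{x,2r}$
preserve $U^+$ and $U^-$, respectively. By
Lemma~\ref{lem:correction},
\begin{equation}\label{eq:sides}
 E_{x,2l}[\gamma^+]=[\gamma^+],\qquad
 E_{x,2r}[\gamma^-]=[\gamma^-].
\end{equation}
Together with~\eqref{eq:theta}, this proves~\eqref{eq:quadratic}.
\end{proof}

If $\delta$ surrounds the chosen arc and one further point, then
$[\delta]=\theta(\gamma^2)\in Q$ for a loop $\gamma$ around that
point. In particular, $\theta(\xi_i^2)\in M^{(1)}$.

\section{The nontrivial characters}\label{sec:support}

For a character $\chi:H'\to\C^\times$, let $\m_\chi\subset\C[H']$ be
its maximal ideal and $Q_\chi$ its generalized eigenspace in $Q$.
We also regard $\chi$ as a character of $F^+$.

\begin{proposition}\label{prop:support}
The space $Q$ is finite-dimensional, and $Q_\chi=0$ unless
$\chi^2=1$. If $\chi\ne1$, then $\m_\chi Q_\chi=0$ and
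$Q_\chi\subseteq M^{(1)}$.
\end{proposition}

Fix $\chi\ne1$. Let $W$ be an irreducible representation of $F/K$ in
which $\chi$ occurs, and let $\phi:Q\to W$ be equivariant. Since
$H^*(H';\chi^{\pm1})=0$, we have $H^2(F/K;W)=0$. By the
inflation--restriction sequence, $\phi\theta$ extends to a cocycle on
$F$. Thus $F$ acts affinely on $W$, with $k\in K$ acting by
translation by $\phi\theta(k)$. If this action has a global fixed
point, then $\phi=0$. Equation~\eqref{eq:quadratic} gives
\begin{equation}\label{eq:involution}
 \gamma^2\text{ acts trivially whenever $\chi$ is nontrivial on both
 $L_\gamma$ and $R_\gamma$.}
\end{equation}

\begin{lemma}\label{lem:large-order}
If $\chi^2\ne1$, then $Q/\m_\chi Q=0$.
\end{lemma}
\begin{proof}
Here $W$ is the two-dimensional representation induced from $\chi$,
and it suffices to show that every $\phi$ vanishes. An element
$f\in F^+$ with $\chi(f)\ne1$ has a unique fixed point in $W$.

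Take six entries of a standard tuple, in increasing order, and
multiply the first two, the middle two, and the last two. Call the
resulting triple \emph{good} if $\chi$ is nontrivial on all three
products and $\chi^2$ is nontrivial on at least one.

\emph{The members of a good triple have the same fixed point.}
Hurwitz moves bring the six entries, unchanged, to the front.
Let $s=\xi\xi'$ be a member with $\chi(s)^2\ne1$, and let $r,u$ be
the other two in either order. For $k\in\Z$, conjugate $\xi$ and
$\xi'$ by $s^k$. One of $r\,s^k\xi s^{-k}$ and $s^k\xi s^{-k}\,r$ is
then an increasing product $\gamma$ of three entries. The class of
$r$ lies in $L_\gamma$ and that of $u$ in $R_\gamma$.
By~\eqref{eq:involution}, $(r\,s^k\xi s^{-k})^2$ acts trivially.

Place the origin at the fixed point of $s$, and write
\[
 s(v)=\mathsf Sv,\qquad r(v)=\mathsf Rv+c,\qquad
 \xi(v)=\mathsf Xv+b.
\]
Conjugation by $\mathsf X$ inverts $\mathsf R$ and $\mathsf S$.
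The translation part of $(r\,s^k\xi s^{-k})^2$ is therefore
\[
 (1+\mathsf R\mathsf S^{2k}\mathsf X)(\mathsf R\mathsf S^kb+c)
 =c+\mathsf S^k(\mathsf R+\mathsf X)b
 +\mathsf S^{2k}\mathsf R\mathsf Xc.
\]
It vanishes for $k=0,1,2$. For each eigenvalue $\mu$ of $\mathsf S$,
the numbers $1,\mu,\mu^2$ are distinct. Hence $c=0$, as claimed.

\emph{A good triple exists.}
The classes of the $\xi_i\xi_{i+1}$ generate $H'$. After Hurwitz
moves, we may therefore assume that $s=\xi_3\xi_4$ has
$\chi(s)^2\ne1$. Conjugating $(\xi_3,\xi_4,\xi_5)$ by its product
multiplies $\chi(\xi_5\xi_6)$ by $\chi(s)^2$ and inverts $\chi(s)$.
So we can arrange $\chi(\xi_5\xi_6)\ne1$. Using
$(\xi_2,\xi_3,\xi_4)$ in the same way, we also arrange
$\chi(\xi_1\xi_2)\ne1$.

\emph{There is a global fixed point.}
Put $a_j:=\xi_{2j-1}\xi_{2j}$ for $j=1,2,3$, and let $o$ be the
common fixed point of this good triple. For $i\geqslant7$, move
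$\xi_i$ unchanged to the fifth position. This exhibits
$(a_1,a_2,\xi_i^{-1}a_3\xi_i)$ as a good triple. Thus $a_3$ fixes
$\xi_i(o)$, and so $\xi_i(o)=o$.

Now fix $j\leqslant3$. Since $m\geqslant8$, the entry $\xi_7$ exists.
Move it to the position after $\xi_{2j}$, leaving the other entries
unchanged. It becomes its conjugate $\eta$ by $a_{j+1}\cdots a_3$,
which fixes $o$. We have
\[
 \chi(a_j)=\chi(\xi_{2j-1}\eta)\,\chi(\xi_{2j}\eta)^{-1}.
\]
So replacing $a_j$ by one of $\xi_{2j-1}\eta$ and $\xi_{2j}\eta$
gives another good triple, and this product fixes $o$. As $\eta$ and
$a_j$ fix $o$, both $\xi_{2j-1}$ and $\xi_{2j}$ do. Hence $F$ fixes
$o$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:support}]
By Lemma~\ref{lem:large-order}, the finitely generated
$\C[H']$-module $Q$ is supported on the finite set of characters
with $\chi^2=1$. It is therefore finite-dimensional.

Let $\chi$ have order $2$, and put $\m:=\m_\chi$. The module
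$Q/\m Q=Q_\chi/\m Q_\chi$ splits according to the two extensions
$\epsilon:F\to\{\pm1\}$ of $\chi$. For one of them, let
$Z\subset\Omega'$ be the set of points whose loops have
$\epsilon=-1$. The other extension corresponds to the complement.
Both sets are nonempty and have even size. Choose a standard tuple in
which the points of $Z$ come first, and consider the affine action on
$W=\C_\epsilon$ given by some $\phi$. The entry $\xi_i$ acts by a
point reflection if $i\in Z$, and by translation by
$\phi\theta(\xi_i^2)/2$ otherwise. The character $\chi$ is nontrivial
on the homology of a side of an odd loop exactly when that side meets
both $Z$ and its complement.

\emph{The case $|Z|\geqslant4$.}
Let $i\notin Z$. The simple loops $\xi_1\xi_2\xi_i$ and
$\xi_1\xi_2(\xi_3\xi_i\xi_3^{-1})$ act by translations, which are
trivial by~\eqref{eq:involution}. Since $\xi_i$ and
$\xi_3\xi_i\xi_3^{-1}$ act by opposite translations, $\xi_i$ acts
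trivially. Applying~\eqref{eq:involution} to $\xi_a\xi_b\xi_i$, for
$a<b$ in $Z$, shows that all the reflections coincide. Thus
$\phi=0$.

\emph{The case $|Z|=2$.}
If $\phi\theta(\xi_i^2)=0$ for all $i\notin Z$, the relation
$\xi_1\cdots\xi_m=1$ shows that the two reflections coincide, so
$\phi=0$. The other extension of $\chi$ falls under the first case.
Hence $Q/\m Q$ is spanned by the images $p_i$ of $\theta(\xi_i^2)$,
$i\notin Z$, and $F$ acts on it through $\epsilon$. By Nakayama's
lemma, $Q_\chi\subseteq M^{(1)}$.

Identify $\m/\m^2$ with $H'_\C$ by $z\mapsto\chi(z)e^z-1$, and
consider the $P$-equivariant surjection
\[
 H'_\C\otimes Q/\m Q\longrightarrow\m Q/\m^2Q.
\]
Let $\gamma=\xi_a\xi_b\xi_c$ with $a<b<c$ outside $Z$. Translations
add, so the image of $\theta(\gamma^2)$ is $p_a+p_b+p_c$. The
character $\chi$ is trivial on $L_\gamma$ and nontrivial on
$R_\gamma$. By~\eqref{eq:quadratic}, $L_\gamma$ annihilates
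$p_a+p_b+p_c$.

The group $P$ sends $\xi_i$ to a conjugate, and hence $p_i$ to
$\pm p_i$. So a finite-index subgroup of $P$ acts trivially on
$Q/\m Q$. This subgroup acts irreducibly on $H'_\C$, so all of
$H'_\C$ annihilates $p_a+p_b+p_c$. These sums span $Q/\m Q$ because
$m-2\geqslant4$. Therefore $\m Q=\m^2Q$, and $\m Q_\chi=0$.
\end{proof}

\section{The trivial character}\label{sec:trivial}

Let $W$ be a $\C[H']$-module with a filtration
$W=W^0\supseteq W^1\supseteq\cdots$ such that
$(e^z-1)W^i\subseteq W^{i+1}$. Then $\gr W$ is a module over
$\Sym(H'_\C)$, with $z\in H'$ acting as $e^z-1$. We write this action
by juxtaposition. Let $\phi:Q\to W$ be $H'$-equivariant, and let
$\bar\theta:K\to\gr^0W$ be induced by $\phi\theta$.

The map $\bar\theta$ is invariant under conjugation by $F^+$.
As $\xi_i$ commutes with its square, $\bar\theta$ has the same value
$p_i$ on all conjugates of $\xi_i^2$ in $F$. Put
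$p_A:=\sum_{i\in A}p_i$ for $A\subseteq\Omega'$.

\begin{lemma}\label{lem:kappa}
There is a linear map $\kappa:\Lambda^2H'_\C\to\gr^0W$ such that
\begin{gather}
 \bar\theta(\gamma^2)=\kappa(\omega_{L_\gamma})+p_A
 \quad\text{for every odd simple loop $\gamma$ around $A$},
 \label{eq:boundary}\\
 \kappa(\omega_{H'})+p_{\Omega'}=0,\label{eq:closed}\\
 u\,\kappa(v,w)+v\,\kappa(w,u)+w\,\kappa(u,v)=0
 \quad\text{in }\gr^1W.\label{eq:jacobi}
\end{gather}
\end{lemma}
\begin{proof}
The group $F^+/[K,F^+]$ is a central extension of $H'$. Hence
$\bar\theta([f,h])$ is an alternating bilinear function of the
classes of $f,h\in F^+$. The loop $\gamma^2$ bounds the double cover
of the inside of $\gamma$. It is thus a product of commutators, one
for each handle, and of one conjugate of $\xi_i^2$ for each $i\in A$.
This gives~\eqref{eq:boundary}, where $\kappa$ is the above bilinear
function up to a sign depending only on orientation conventions.

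Taking $\gamma=\xi_1\cdots\xi_{m-1}=\xi_m^{-1}$
gives~\eqref{eq:closed}. The Hall--Witt identity in the metabelian
group $F^+/[K,K]$ gives~\eqref{eq:jacobi}.
\end{proof}

We shall use the following density argument. Fix a three-element set
$A\subset\Omega'$. The group $P$ permutes the simple loops around
$A$, and its image in $\Sp(H'_\C)$ is Zariski dense. So a polynomial
identity that holds for the splittings $L_\gamma\oplus R_\gamma$ of
all these loops holds for every splitting $L\oplus L^\perp$ of
$H'_\C$ with $L$ a symplectic plane.

\begin{lemma}\label{lem:degree}
For $z\in H'_\C$ and $i,j\in\Omega'$, we have
$z^2p_i=z^2p_j$ and $z^3p_i=0$.
\end{lemma}
\begin{proof}
Assume $z\ne0$, fix a three-element set $A$, and put
$\beta(a,b):=\kappa(a,b)+\omega(a,b)p_A$.
Equations~\eqref{eq:quadratic} and~\eqref{eq:boundary}, with density,
give
\begin{equation}\label{eq:beta}
 a\,z\,\beta(a,b)=0\qquad(a,b\in z^\perp).
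\end{equation}
This holds first when $\omega(a,b)\ne0$, and then in general by
continuity. Comparing two sets $A$ that differ by exchanging $i$ and
$j$ gives $a\,z\,(p_i-p_j)=0$ for $a\in z^\perp\setminus\C z$.
By linearity, this also holds for $a=z$, proving the first assertion.

Polarize~\eqref{eq:beta} in $a$ in the direction $z$, and then
exchange $a$ and $b$. We obtain
\[
 z\,a\,\beta(b,z)=z^2\beta(a,b)=z\,b\,\beta(z,a).
\]
Equation~\eqref{eq:jacobi} reads
$z\beta(a,b)+a\beta(b,z)+b\beta(z,a)=\omega(a,b)\,z\,p_A$.
Multiplying it by $z$ gives
\[
 3z^2\beta(a,b)=\omega(a,b)\,z^2p_A.
\]
Multiply by $a$ and use~\eqref{eq:beta}. Then $a\,z^2p_A=0$ for
$a\in z^\perp\setminus\C z$, and hence for $a=z$. By the first
assertion, $0=z^3p_A=3z^3p_i$.
\end{proof}

\section{Finite dimensionality and the level}\label{sec:finite}

We first reduce to curves surrounding three points.

\begin{lemma}\label{lem:quotient}
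The group $\Sp[2]$ acts trivially on $M/M^{(1)}$, and this quotient
is finite-dimensional.
\end{lemma}
\begin{proof}
Let $W$ be the image of $Q$ in $M/M^{(1)}$. By
Proposition~\ref{prop:support}, the augmentation ideal $\m$ of
$\C[H']$ is nilpotent on $W$. Apply Section~\ref{sec:trivial} with
$W^i=\m^iW$. All $p_i$ vanish, so the image of $\kappa$ is
$\gr^0W$ by~\eqref{eq:generators} and~\eqref{eq:boundary}.

If $\gamma$ surrounds three points, then $[\gamma^-]\in M^{(1)}$.
By~\eqref{eq:sides}, $L_\gamma$ fixes the image of
$\theta(\gamma^2)$. Density gives $a\,\kappa(a,b)=0$ for all $a,b$.
The trilinear map $u\,\kappa(v,w)$ is therefore alternating, and it
vanishes by~\eqref{eq:jacobi}. So $\m W=\m^2W$, and $H'$ acts
trivially on $W$.

Now let $\delta$ be an odd curve whose inside has homology $U\ne0$.
Choose any arc inside $\delta$, with class $x$, and write
$\delta=\gamma^+$. For $z\in U^\perp$, the element $E_{x,2z}$ fixes
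$[\gamma^-]$ by~\eqref{eq:sides}, and it fixes $\theta(\gamma^2)$
modulo $M^{(1)}$. So it fixes $[\delta]$ modulo $M^{(1)}$.

The classes of such arcs generate $U$, and $T_{2z}$ fixes $[\delta]$
by Lemma~\ref{lem:correction}. The second formula
in~\eqref{eq:eichler} now shows that $E_{u,2z}$ fixes $[\delta]$
modulo $M^{(1)}$ for all $u\in U$. By the first formula and
Lemma~\ref{lem:correction}, so does every $T_{u+z}^2$. Thus $\Sp[2]$
acts trivially by (S1). The pure mapping class group has finitely
many orbits of odd curves, so the quotient is finite-dimensional.
\end{proof}

\begin{proposition}\label{prop:decomposition}
The space $M$ is finite-dimensional, and
\[
 M=M_0\oplus\bigoplus_{k\geqslant1}V_{k,k}\otimes M_k,
\]
where $\Sp[4]$ acts trivially on $M_0$ and $\Sp[2]$ acts trivially on
$M_k$ for $k\geqslant1$.
\end{proposition}
\begin{proof}
\emph{Unipotence.}
Let $\delta$ surround three points, with homology $U$ inside. Since
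$B_3$ maps onto $\Sp(U)$, every primitive $x\in U$ is the class of an
arc inside $\delta$. The corresponding module $Q$ contains
$[\delta]$. All arcs are equivalent under $\Mod(S,\Omega)$, so
$N:=\dim Q$ does not depend on the arc. By
Proposition~\ref{prop:support},
\[
 (E_{x,4z}-1)^N[\delta]=0\qquad(z\in U^\perp).
\]
Any $v\in H$ has the form $cx+z$ with $c\in\Z$, $x\in U$ primitive
and $z\in U^\perp$. Equation~\eqref{eq:eichler} and
Lemma~\ref{lem:correction} give $(T_v^4-1)^N[\delta]=0$.
As $\delta$ is arbitrary, $(T_v^4-1)^NM^{(1)}=0$.
By~\eqref{eq:eichler}, every $E_{u,z}^4$ is also unipotent on
$M^{(1)}$.

\emph{Finite dimensionality.}
In (S2), split each cyclic factor into cosets of its subgroup of
fourth powers, and move the coset representatives to the right.
This writes $\Sp(H)$ as a finite union of sets $C_1\cdots C_s\,h$,
where each $C_i$ is generated by some $T_v^4$ or $E_{u,z}^4$.
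The sets with $h\in\Gamma$ cover $\Gamma$. By unipotence, the
$C_i$-translates of a finite-dimensional subspace of $M^{(1)}$ span a
finite-dimensional subspace. Hence the span $M^{(1)}$ of the orbit
$\Gamma[\delta]$ is finite-dimensional. So is $M$, by
Lemma~\ref{lem:quotient}.

\emph{The level.}
Decompose $M=\bigoplus V_\lambda\otimes M_\lambda$ as in (S3).
Each $T_v^4$ is unipotent on $M$ and on $V_\lambda$, and has finite
order on $M_\lambda$. It therefore acts trivially on $M_\lambda$,
and so does $\Sp[4]$ by (S1).

Suppose $\lambda\ne0$ and $M_\lambda\ne0$. By
Lemma~\ref{lem:quotient}, the summand $V_\lambda\otimes M_\lambda$ is
spanned by the components of the classes $[\delta]$ as above. Such a
component is fixed by a finite-index subgroup of
$\Sp(U)\times\Sp(U^\perp)$ acting trivially on $M_\lambda$. By Zariski
density and (S5), $\lambda=(k,k)$ with $k\geqslant1$, and the
component is $w_k(U)\otimes f_\delta$ for some
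$f_\delta\in M_\lambda$.

Fix a primitive $x\in U$. By~\eqref{eq:eichler}, the elements
$E_{x,2z}$ define an action of $U^\perp\cong H'$ on $M_\lambda$.
Let $f_\chi$ be the component of $f_\delta$ in the eigenspace of a
character $\chi\ne1$. Then $w_k(U)\otimes f_\chi$ lies in the
projection of $Q_\chi$, so it is an eigenvector by
Proposition~\ref{prop:support}. But $E_{x,2z}$ does not fix $w_k(U)$
for $z\ne0$, by~\eqref{eq:nonzero}. Hence $f_\chi=0$.

Thus all $E_{x,2z}$ fix $f_\delta$. By~\eqref{eq:eichler} and
Lemma~\ref{lem:correction}, so do all $T_v^2$. The vectors $f_\delta$
span $M_\lambda$, and (S1) completes the proof.
\end{proof}

\section{The multiplicities}\label{sec:multiplicities}

\subsection{The nontrivial algebraic summands}

\begin{proposition}\label{prop:multiplicities}
We have $\dim M_1\leqslant2g+1$, $\dim M_2\leqslant1$, and $M_k=0$
for $k\geqslant3$.
\end{proposition}
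\begin{proof}
For $k\geqslant1$, the dual of $M_k$ is $\Hom_{\Sp[2]}(M,V_{k,k})$.
Let $\phi$ belong to this space. The pure mapping class group is
transitive on the curves $\delta$ surrounding a given three-element
set $A\subset\Omega$. By Lemma~\ref{lem:correction} and (S5), there
is a function $f$ on three-element sets such that
\[
 \phi[\delta]=f(A)\,w_k(U),
\]
where $U$ is the homology inside $\delta$. By
Lemma~\ref{lem:quotient}, $f$ determines $\phi$.

Choose an arc with endpoints $q,q'$ and class $x$. Choose $y$ with
$\omega(x,y)=1$, and identify $H'$ with $\langle x,y\rangle^\perp$.
Let $W\subseteq V_{k,k}$ be the fixed space of $T_x$; it contains
$\phi(Q)$. Grade $W$ by the weights of the torus
$(x,y)\mapsto(tx,t^{-1}y)$. These weights are nonnegative, and $X_z$
raises them by one. So Section~\ref{sec:trivial} applies, with $W^i$
the sum of the weight spaces of weight at least $i$. We identify
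$\gr W$ with $W$, so that $z$ acts as $2X_z$.

Put $w:=w_k(\langle x,y\rangle)$, a vector of weight zero.
Every symplectic plane containing $x$ is
$E_{x,z}\langle x,y\rangle$ for some $z$. Hence
\[
 p_i=f(q,q',i)\,w\qquad(i\in\Omega').
\]
By~\eqref{eq:nonzero}, $z^jw\ne0$ for $z\ne0$ and $j\leqslant k$.

\emph{The case $k\geqslant2$.}
If $k\geqslant3$, Lemma~\ref{lem:degree} gives $f=0$. If $k=2$, it
gives $f(q,q',i)=f(q,q',j)$ for all $i,j\in\Omega'$. The pair $q,q'$
is arbitrary, so $f$ is constant.

\emph{The case $k=1$.}
Let $\gamma$ surround a three-element set $A\subset\Omega'$, and let
$U^-$ be the homology inside $\gamma^-$. For $l\in U^-$, direct
calculation gives $(E_{x,2l}-1)\omega_{U^-}=-2x\wedge l$.
By~\eqref{eq:theta} and~\eqref{eq:sides},
\[
 l\,\bar\theta(\gamma^2)=2f(A)\pr(x\wedge l)=f(A)\,l\,w.
\]
Put $C:=f(A)-\sum_{i\in A}f(q,q',i)$.
Equation~\eqref{eq:boundary} and density give
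\begin{equation}\label{eq:C}
 a\,\kappa(a,b)=C\,\omega(a,b)\,a\,w\qquad(a,b\in H'_\C).
\end{equation}
The left side does not involve $A$, so neither does $C$.

It follows that $f(\pi\cup\{i\})-f(\pi\cup\{j\})$ has the same value
on any two disjoint pairs $\pi\subset\Omega\setminus\{i,j\}$.
Any two pairs in this set are disjoint from a third, so the
difference is independent of $\pi$. Hence there are numbers $f_i$,
$i\in\Omega$, with
\[
 f(A)=\sum_{i\in A}f_i,\qquad C=-3(f_q+f_{q'}).
\]

Equations~\eqref{eq:C} and~\eqref{eq:jacobi} imply
\[
 z\,\kappa(a,b)=\frac C3\bigl(2\omega(a,b)z+\omega(z,b)a
 -\omega(z,a)b\bigr)w.
\]
Indeed, the right side satisfies both equations, so the difference
of the two sides is alternating and has cyclic sum zero. Summing over
a symplectic basis gives
$z\,\kappa(\omega_{H'})=\frac C3(m-1)\,z\,w$.
Now~\eqref{eq:closed} yields
\[
 0=\frac C3(m-1)+\sum_{i\in\Omega'}f(q,q',i)=\sum_{i\in\Omega}f_i.
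\]
The possible functions $f$ therefore form a space of dimension at
most $2g+1$.
\end{proof}

\subsection{The summand of level four}

\begin{proposition}\label{prop:level-four}
The third coordinate in~\eqref{eq:coordinates} and the inclusion
$\SI_g\leqslant\SMod_g[4]$ induce an isomorphism
$M_0\cong\C\oplus H_1(\SMod_g[4];\C)$.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:decomposition}, $M_0$ is the space of
$\Sp[4]$-coinvariants of $M$. The five-term sequence and (S4) give
an exact sequence
\[
 \C\cong H_2(\Sp[4];\C)\longrightarrow M_0\longrightarrow
 H_1(\SMod_g[4];\C)\longrightarrow0.
\]
The third coordinate is a nonzero $\Gamma$-invariant functional on
$M_0$. If it vanished on the image of the first map, it would define
a nonzero invariant class in $H^1(\SMod_g[4];\C)$. Such a class comes
from $H^1(\SMod_g;\C)$, which is zero because $\SMod_g$ has finite
abelianization. So the image of the first map is a line on which the
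functional is nonzero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:existence} defines an equivariant map from the
left side of~\eqref{eq:main} to the right side. We check over $\C$
that it is an isomorphism on each summand in
Proposition~\ref{prop:decomposition}.

The first coordinate is nonzero by~\eqref{eq:nonzero}. In the
notation of the proof of Proposition~\ref{prop:multiplicities}, the
coefficient of $p$ in the second coordinate has
$f_i=1-(2g+2)\delta_{ip}$. As $p$ varies, these vectors span a space
of dimension $2g+1$. Proposition~\ref{prop:multiplicities} therefore
gives the isomorphism on the summands with $k\geqslant1$.
Proposition~\ref{prop:level-four} gives it on $M_0$.

By~\eqref{eq:KM} and~\eqref{eq:central} below,
$H_1(\SMod_g[4];\Q)$ has dimension $3\binom{2g+2}4+2g^2+g-1$.
The other three summands have dimensions
\[
 \tfrac13g(g-1)(2g-1)(2g+3),\qquad(2g+1)(2g^2-g-1),\qquad1.
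\]
Their total is the stated polynomial.
\end{proof}

\section{Finite-index subgroups and braid groups}\label{sec:subgroups}

\begin{proof}[Proof of Theorem~\ref{thm:finite-index}]
Put $G_0:=G\cap\SMod_g[4]$, and let $\Gamma_0$ be its image in
$\Sp[4]$. By Theorem~\ref{thm:main} and Zariski density, $M$ has the
same coinvariants under $\Gamma_0$ and $\Sp[4]$. By (S4) and
transfer, inclusion of these two groups induces isomorphisms on
rational $H_1$ and $H_2$. Comparing five-term sequences gives
\[
 H_1(G_0;\Q)\cong H_1(\SMod_g[4];\Q).
\]
Now take coinvariants under the finite group
$G/G_0\cong(G\cdot\SMod_g[4])/\SMod_g[4]$.
\end{proof}

Let $n=2g+1$. The image of $B_n$ in $\SMod_g$ is the stabilizer of a
point of $\Omega$. The kernel is generated by the square of the full
twist, which is central and has nonzero exponent sum. So if $G$ is a
subgroup of this stabilizer and $\widetilde G$ is its preimage, then
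\begin{equation}\label{eq:central}
 H_1(\widetilde G;\Q)\cong H_1(G;\Q)\oplus\Q.
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:braid}]
Put $d:=\gcd(\ell,4)$. By (S1), $\Sp[\ell]\cdot\Sp[4]=\Sp[d]$.
The image of $B_n$ contains $\Sp[4]$, so
$B_n[\ell]\cdot B_n[4]=B_n[d]$.
Theorem~\ref{thm:finite-index} and~\eqref{eq:central} give
$H_1(B_n[\ell];\Q)\cong H_1(B_n[d];\Q)$.
For $d=1$ and $d=2$, the group $B_n[d]$ is the braid group and the
pure braid group, respectively. For $d=4$, use~\eqref{eq:KM}.
The last assertion is~\eqref{eq:central} with $G=\SI_g$.
\end{proof}

\section{Genus three}\label{sec:genus-three}

The proof of Lemma~\ref{lem:large-order} uses a seventh point of
$\Omega'$, which does not exist when $g=3$. In that genus there is
additional homology at level three. We find it on a Hurwitz space;
compare the Picard group calculations of Canning and
Larson~\cite{CL}.

\begin{proposition}\label{prop:genus-three}
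We have $H_1(\SMod_3[3];\Q)\ne0$. Consequently,
Theorems~\ref{thm:main} and~\ref{thm:finite-index} fail for $g=3$.
\end{proposition}
\begin{proof}
Let $\mathcal J\to\mathcal M_2$ be the universal Picard variety of
degree $3$, regarded as a smooth orbifold. We have
$H^2(\mathcal M_2;\Q)=0$. The hyperelliptic involution acts by $-1$
on the first cohomology of a fiber, and the invariants in its second
cohomology form a line. The Leray spectral sequence gives
$\dim H^2(\mathcal J;\Q)\leqslant1$.

The bundles $K_C(p)$ form an irreducible divisor in $\mathcal J$, as
do the bundles $\mathcal O_C(3p)$. These divisors are distinct:
$K_C(p)$ has a base point, while $\mathcal O_C(3p)$ has none unless
$p$ is a Weierstrass point. If $Y$ is the complement of their union,
the exact sequence
\[
 H^1(Y;\Q)\longrightarrow\Q^2\longrightarrow H^2(\mathcal J;\Q)
\]
shows that $H^1(Y;\Q)\ne0$.

A bundle of degree $3$ on a curve of genus $2$ defines a pencil.
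This pencil has a base point exactly when the bundle is some
$K_C(p)$. Otherwise it defines a triple cover of $\mathbb P^1$, which
is simply branched unless the bundle is some $\mathcal O_C(3p)$.
So $Y$ is the Hurwitz space of connected triple covers simply
branched over eight points.

Its orbifold fundamental group is therefore the stabilizer in
$\Mod(S,\Omega)$ of the conjugacy class of a surjection
$\pi_1(S\setminus\Omega)\to\mathfrak S_3$ sending peripheral loops
to transpositions. This conjugacy class is determined by the induced
character $H\to\Z/3\Z$ up to sign. The stabilizer thus contains
$\SMod_3[3]$ as a subgroup of finite index, and transfer gives the
first assertion.

The group $\SMod_3[3]\cdot\SMod_3[4]=\SMod_3$ has finite
abelianization, so Theorem~\ref{thm:finite-index} fails for $g=3$.
Its deduction from Theorem~\ref{thm:main} is valid in that genus,
so Theorem~\ref{thm:main} fails as well.
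\end{proof}

We have not determined $H_1(\SI_3;\Q)$. Corollary~\ref{cor:braid}
also leaves aside braid groups with an even number of strands.

\end{document}
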